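\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\parag}[1]{\refstepcounter{theorem}\par\medskip\noindent\textbf{\thetheorem.\ #1.}\ }

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\AH}{AH}
\newcommand{\ZZ}{\mathbb{Z}}
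\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Kb}{{\bar K}}
\newcommand{\eps}{\varepsilon}

\title{Finitely presented analytic groups over pro-$p$ domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compact group of positive dimension which is analytic over a pro-$p$ domain $R$ of Krull dimension at least two is never finitely presented. There is no assumption on the prime $p$, on the characteristic of $R$ or on the Lie algebra of the group. Thus every finitely presented compact analytic group is analytic over $\ZZ_p$ or over $\FF_p[[t]]$. The relations are detected by central extensions attached to Hilbert symbols in characteristic $0$, and to infinitesimal thickenings of curves in characteristic $p$. As an application, we answer for every $R$ the question of Lubotzky and Shalev whether $R$-perfect groups are finitely presented.
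\end{abstract}

\tableofcontents

\section{Introduction}

In all that follows, $p$ is a prime and $R$ is a \emph{pro-$p$ domain}, that is, an infinite complete Noetherian local domain with finite residue field of characteristic $p$. Its maximal ideal is $\fm$, its fraction field is $K$, and $\Kb$ is an algebraic closure of $K$. We fix a formal group law $F$ of dimension $d\ge1$ over $R$, with Lie algebra $\fg=R^d$. For an ideal $\fa\subset\fm$, we let $F(\fa)$ be the set of $d$-tuples of elements of $\fa$ with the multiplication given by $F$. This is a pro-$p$ group, and we put $G:=F(\fm)$.

\subsection{Motivation, results and plan}

\parag{Motivation}
The groups $F(\fm^N)$ are called \emph{$R$-standard}. They are the local models of Lie theory over $R$: every $R$-analytic group of positive dimension has an open $R$-standard subgroup, see \cite[chap.~13]{DDMS99} and \cite{JK07}. When $R=\ZZ_p$, Lazard's theory shows that they are all finitely presented as pro-$p$ groups \cite[chap.~4 and 8]{DDMS99}. Over other rings they need not be finitely generated, as the additive group shows. For this reason Lubotzky and Shalev \cite{LS94} singled out the \emph{$R$-perfect} groups, which are the groups $F(\fm)$ such that the Lie algebra $\fg/\fm\fg$ is perfect. They proved that these are finitely generated and satisfy the Golod--Shafarevich inequality, and they asked whether they are finitely presented.

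The results we know of in this direction concern semisimple algebraic groups. Over $\FF_q[[t]]$, Capdeboscq, Lubotzky and R\'emy \cite{CLR16} found presentations of bounded size for Chevalley groups of higher rank. Over rings of larger dimension, Kassabov and Nikolov \cite{KN06} and A.~and I.~Rapinchuk \cite{RR11} studied the congruence kernels of Chevalley groups by means of $K_2$. Their work exhibits large central extensions, from which one can extract examples of congruence subgroups of $\SL_n$ with no finite presentation. These arguments use root subgroups. A general formal group law has no root subgroups over $R$, and it need not be semisimple or come from an algebraic group.

Our purpose is to show that, in spite of this, the Krull dimension of $R$ alone rules out a finite presentation, for every formal group law.

\parag{Results}
Having a finite pro-$p$ presentation is invariant under commensurability. So we may call a compact $R$-analytic group \emph{finitely presented} if its open pro-$p$ subgroups are. For a finitely generated pro-$p$ group, the condition means that $\mathrm{H}^2(-,\FF_p)$ is finite.

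\begin{theointro}[see~\ref{main}]\label{thmA}
If $R$ has Krull dimension at least $2$, then no compact $R$-analytic group of positive dimension is finitely presented.
\end{theointro}

A pro-$p$ domain of dimension $1$ is finite and free over $\ZZ_p$ or $\FF_p[[t]]$. By restriction of scalars, it follows that a finitely presented compact group which is analytic over some pro-$p$ domain is analytic over one of these two rings. The answer to the question of Lubotzky and Shalev is now as follows; item~(1) is Lazard's theorem.

\begin{theointro}[see~\ref{perfect}]\label{thmB}
{\rm (1)} If $R$ has dimension $1$ and characteristic $0$, all $R$-perfect groups are finitely presented.

\noindent{\rm (2)} If $R$ has dimension $1$ and characteristic $p$, some $R$-perfect groups are finitely presented and some are not.

\noindent{\rm (3)} If $R$ has dimension at least $2$, no $R$-perfect group is finitely presented.
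\end{theointro}

\parag{Comments}
Two commuting elements of $G$ have a well-defined commutator in any central extension of $G$. If $G$ has $r$ defining relations, these commutators lie in a group with $r$ generators. We pull back Steinberg's central extension along the adjoint representation, and we look for many commuting pairs with independent commutators.

In characteristic $0$, the exponential supplies commuting pairs, and their commutators are governed by the Killing form. In characteristic $p$ there is no exponential, and the Killing form may vanish. We replace the former by a Cartan subgroup of $F$, which we construct over $R$ itself. We replace the latter by the sum of the squares of the weights of a coroot. This is a positive integer, possibly divisible by $p$, so we need commutators of large order. We obtain them from the points of $F$ with values in $k[[a]][b]/(b^m)$ for large $m$.

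The action of $G$ on its own jets, on which the construction rests, comes from the work on linearity of Camina and du~Sautoy \cite{CdS04} and of Jaikin-Zapirain and Klopsch \cite{JK07}. Algebraic hulls and Cartan subgroups of formal groups over a field go back to Dieudonn\'e \cite{Di73}. We prove the facts that we need about them, because we have to control denominators.

\parag{Further developments}
Theorem~\ref{thmB} decides for which rings all, some or none of the perfect groups are finitely presented. In case~(2) we do not give a criterion for an individual group. The example of Section~\ref{sec:perfect} shows that such a criterion must depend on more than the semisimple quotient.

\parag{Plan of the article}
We close this introduction with two facts on power series. Section~\ref{sec:symbols} provides the central extensions. In Section~\ref{sec:jets} we attach algebraic groups to $F$ and dispose of the solvable case. In Section~\ref{sec:cartan} we construct commuting elements in characteristic $p$. Theorem~\ref{thmA} is proved in Section~\ref{sec:main}, and Theorem~\ref{thmB} in Section~\ref{sec:perfect}.

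\subsection{Power series generalities}

By an \emph{extension} of $R$ we mean the integral closure $S$ of $R$ in a finite subextension of $\Kb/K$. It is a pro-$p$ domain, finite over $R$, with maximal ideal written $\fm_S$. In characteristic $p$, the ring $S^{1/p}$ is again an extension. We use freely Cohen's structure theorem, the openness of the regular locus, and the existence of a discrete valuation dominating a Noetherian local domain; see \cite{Ma86}. The valuation of a tuple is the least valuation of its entries. We write $X=(X_1,\dots,X_d)$.

\begin{lemma}\label{series}
Let $S$ be $R$ or an extension of $R$.

\noindent{\rm (1)} Let $f$ be a nonzero tuple of elements of $S[[X]]$, of order $k$. Let $v$ be a discrete valuation dominating $S$ and let $0\ne\tau\in\fm$. There exist $x\in R^d$ and $c\in\ZZ$ such that $v(f(\tau^jx))=jk\,v(\tau)+c$ for all large $j$. In particular $f$ does not vanish identically on $G$.

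\noindent{\rm (2)} Let $\varphi\in S[[X]]^d$ satisfy $\varphi(0)=0$, and let $\Delta\in S$ be a nonzero multiple of its Jacobian determinant at $0$. Then the inverse $\psi$ of $\varphi$ over $\Frac(S)$ satisfies $\psi(\Delta^2X)\in\Delta\, S[[X]]^d$.
\end{lemma}

\begin{proof}
(1) Since $R$ is infinite, the homogeneous part $f_k$ is nonzero at some $x\in R^d$. We have $f(\tau^jx)=\tau^{jk}(f_k(x)+\tau^jz_j)$ with $z_j$ a tuple in $S$, whence the claim.

(2) Let $J$ be the Jacobian matrix at $0$. The matrix $J'=\Delta J^{-1}$ has entries in $S$. The series $\varphi_1(X)=\Delta^{-2}J'\varphi(\Delta X)$ has coefficients in $S$ and linear part $X$, so it is invertible over $S$. Finally $\psi(\Delta^2X)=\Delta\,\varphi_1^{-1}(J'X)$.
\end{proof}

\section{Central extensions from symbols}\label{sec:symbols}

This section does not involve $F$. We explain how symbols give lower bounds for the number of relations of a pro-$p$ group, and then we describe the two kinds of symbols that we shall use.

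\subsection{Commutators and relations}

\begin{definition}
Let $A$ be a finite commutative local ring whose residue field has more than five elements, and $M$ a finite abelian $p$-group, written additively. A \emph{symbol} is a bimultiplicative map $s:A^\times\times A^\times\to M$ such that $s(u,-u)=0$ and $s(u,1-u)=0$ whenever the arguments are units.
\end{definition}

\begin{prop}\label{steinberg}
For each symbol $s$ there is a central extension of $\SL_n(A)$ by $M$ with the following property. If $g,h$ are commuting upper triangular matrices, the commutator of their lifts is $\sum_i s(g_{ii},h_{ii})$.
\end{prop}

\begin{proof}
By van der Kallen \cite[Thm.~8.4]{vdK77}, the Steinberg symbol with values in $K_2(A)$ is universal for such a ring $A$. So $s$ defines a homomorphism $K_2(A)\to M$. We push out the central extension $\St(A)\to\SL(A)$ along it and restrict to $\SL_n(A)$. For diagonal matrices, the formula is \cite[Lemma~8.3]{Mi71}. The subgroup of $\St(A)$ generated by the $x_{ij}(a)$ with $i<j\le n$ maps isomorphically onto the unitriangular group, and it is normalized by the lifts of diagonal matrices \cite[\S~9]{Mi71}. Hence the extension of the triangular group is pulled back from that of its diagonal quotient, and the formula follows.
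\end{proof}

Let $\Pi$ be a pro-$p$ group, $s$ a symbol and $\rho:\Pi\to\SL_n(A)$ a continuous homomorphism. For commuting $g,h\in\Pi$, we write $\langle g,h\rangle\in M$ for the commutator of lifts of $\rho(g)$ and $\rho(h)$. If $\rho$ takes its values in $\GL_n(A)$, we apply this to the direct sum of $\rho$ and its dual, with the dual basis in reverse order. In that case, when $\rho(g)$ and $\rho(h)$ are upper triangular, we have:
\begin{equation}\label{eq:comm}
\langle g,h\rangle=2\sum_i s\big(\rho(g)_{ii},\rho(h)_{ii}\big).
\end{equation}

\begin{prop}\label{bound}
Assume that $\Pi$ has a finite presentation with fewer than $r$ relations. Consider finitely many pairs $(s_j,\rho_j)$ as above, where $s_j$ has values in $M_j$. Then the elements $(\langle g,h\rangle_j)_j$, for all commuting $g,h\in\Pi$, lie in a subgroup of $\bigoplus M_j$ with fewer than $r$ generators. In particular, the group that they generate does not contain $(\ZZ/p)^r$.
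\end{prop}

\begin{proof}
Write $\Pi=\Phi/N$ with $\Phi$ a free pro-$p$ group. The pairs $(s_j,\rho_j)$ define a central pro-$p$ extension of $\Pi$ by $\bigoplus M_j$, and $\Phi\to\Pi$ lifts to it. The image of $N$ is central, so it is generated by the images of the relations. If $g$ and $h$ commute, the commutator of their lifts to $\Phi$ lies in $N$.
\end{proof}

\subsection{The Hilbert symbol}

Let $L$ be a finite extension of $\QQ_p$ containing a primitive $p^\nu$-th root of unity $\zeta$, and let $O$ be its ring of integers. We write $(\,,)$ for the Hilbert symbol of $L$ of order $p^\nu$, with values in $\ZZ/p^\nu$; see \cite[chap.~XIV]{Se79}. If the residue field has more than five elements, it induces a symbol on $O/p^N$ for large $N$. Item~(1) below is a weak form of Kurihara's exponential \cite{Ku98}.

\begin{lemma}\label{hilbert}
{\rm (1)} There is an additive map $E:\Omega^1_{O/\ZZ}\to\ZZ/p^\nu$ such that $E(x\dlog\beta)=(\exp(p^4x),\beta)$ for $x\in O$ and $\beta\in O^\times$. It satisfies $(\exp(p^4x),\exp(p^4y))=E(p^4x\,\mathrm{d}y)$ for $x,y\in O$.

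\noindent{\rm (2)} For $\alpha\in\ZZ_p^\times$, we have $(\alpha,\zeta)=0$ if and only if $\alpha^{[L:\QQ_p]}\equiv1 \pmod{p^{2\nu}}$.
\end{lemma}

\begin{proof}
(1) Let $0\neq z\in p^2O$. Consider the Artin--Hasse series
\[
\AH(z)=\exp\Big(\sum_{i\ge0}z^{p^i}/p^i\Big)=\prod_{p\nmid n}(1-z^n)^{-\mu(n)/n}.
\]
Since $n(1-z^n,z)=(1-z^n,z^n)=0$, we get $(\AH(z),z)=0$ by continuity. Write $\AH(z)=\exp(z)w$ with $w=\exp(\sum_{i\ge1}z^{p^i}/p^i)$. Then $w^p=\AH(z^p)$, so that $p^2(w,z)=(\AH(z^p),z^p)=0$. Therefore $(\exp(p^2z),z)=0$.

For $x,\beta\in O$, put $D(x,\beta)=(\exp(p^4x\beta),\beta)$, with $D(x,0)=0$. This is additive in $x$, and $D(x,\beta\beta')=D(x\beta',\beta)+D(x\beta,\beta')$. For $x\ne0$, taking $z=p^2x\beta$ above gives $D(x,\beta)=-(\exp(p^4x\beta),p^2x)$, which is additive in $\beta$. Thus $\beta\mapsto D(-,\beta)$ is a derivation $O\to\Hom(O,\ZZ/p^\nu)$, and it defines $E$ by $E(x\,\mathrm{d}\beta)=D(x,\beta)$. The last formula holds because $\dlog\exp(p^4y)=p^4\,\mathrm{d}y$ modulo $p^\nu\Omega^1_{O/\ZZ}$.

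(2) The symbol vanishes if and only if the norm residue automorphism of $\alpha$ fixes $\zeta^{1/p^\nu}$. This automorphism raises roots of unity of $p$-power order to the power $N_{L/\QQ_p}(\alpha)^{-1}$.
\end{proof}

\subsection{Differential symbols}

In characteristic $p$, we obtain symbols of large order by lifting $\dlog u\wedge\dlog v$ to characteristic $0$. This is an elementary instance of the crystalline symbols of Bloch \cite{Bl77}.

\begin{lemma}\label{diffsymbol}
Let $k$ be a finite field of characteristic $p$ with more than five elements. Let $\nu,r,h\ge1$ be integers with $p\nmid h$. For $N$ large, there is a symbol $s$ on $A=k[a,b]/(a^N,b^{p^\nu+1})$ such that the elements
\[
s(1-a^nb,\,1-a^h),\qquad h\le n<h+r,
\]
generate a group isomorphic to $(\ZZ/p^\nu)^r$.
\end{lemma}

\begin{proof}
Put $q=p^\nu$ and take $N\ge q(2h+r)$. Given $u,v\in A^\times$, choose lifts $\tilde u,\tilde v\in W(k)[[a,b]]$ and write
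\[
\dlog\tilde u\wedge\dlog\tilde v=\sum_{i,j}c_{i,j}\,a^ib^j\,\dlog a\wedge\dlog b .
\]
Let $s(u,v)\in W_\nu(k)^r$ be the family of the $c_{q(n'+h),\,q}$ modulo $q$, for $h\le n'<h+r$.

This does not depend on the lifts. Indeed, two lifts of $u$ differ by a factor $(1+pz)(1+z')$ with $z'\in(a^N,b^{q+1})$. The second factor does not affect the coefficients under consideration. The first changes the form by an exact form, because $\log(1+pz)\in W(k)[[a,b]]$, and the coefficient $c_{i,j}$ of an exact form lies in the ideal $(i,j)$ of $W(k)$. Lifting $1-u$ to $1-\tilde u$ and $-u$ to $-\tilde u$, we see that $s$ is a symbol. Finally:
\[
\dlog(1-a^nb)\wedge\dlog(1-a^h)=-h\sum_{j,l\ge1}a^{nj+hl}b^j\,\dlog a\wedge\dlog b .
\]
The equation $nq+hl=q(n'+h)$ has the solution $l=q$ if $n'=n$. If $n'<n$, it forces $h\mid n-n'$ and hence $l\le0$. So the $r$ elements form a triangular matrix over $\ZZ/q$ with invertible diagonal.
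\end{proof}

\section{The adjoint action on jets}\label{sec:jets}

The action of $F$ on its Lie algebra loses too much information in characteristic $p$, so we let $F$ act on its jets of all orders. For the facts on linear algebraic groups used from here on, we refer to \cite{Bo91}.

\subsection{Algebraic hulls}

Let $c(X,Y)\in R[[X,Y]]^d$ be the series that expresses the conjugate $XYX^{-1}$. Let $\bA_m$ be the affine group scheme of $m$-jets of automorphisms of formal affine $d$-space fixing the origin. Thus $\bA_1=\GL_d$, and the kernel of $\bA_m\to\bA_1$ is unipotent. The $m$-jet of $Y\mapsto c(X,Y)$ is an element $\rho_m(X)\in\bA_m(R[[X]])$. It defines a homomorphism $\rho_m$ from $F$ to $\bA_m$, and $\rho_1=\Ad$. We let $\bH_m$ be the Zariski closure of $\rho_m(G)$ in $\bA_{m,K}$.

\begin{prop}\label{hull}
{\rm (1)} A regular function on $\bA_{m,\Kb}$ vanishes on $\bH_m$ if and only if it vanishes at $\rho_m(X)$. The groups $\bH_m$ are smooth and connected, and the maps $\bH_{m+1}\to\bH_m$ are surjective.

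\noindent{\rm (2)} Each element $a=(a_m)$ of $\varprojlim\bH_m(\Kb)$ is an automorphism of $F$ over $\Kb$, and we have $\rho_m(a(X))=a_m\,\rho_m(X)\,a_m^{-1}$.

\noindent{\rm (3)} There is an integer $m$ with the following two properties. For each extension $S$, the kernel of $\rho_m$ on $F(\fm_S)$ is central. The kernel of $\mathrm{d}\rho_m$ on $\fg_\Kb$ is fixed pointwise by $\bH_1$.
\end{prop}

\begin{proof}
(1) After multiplication by a scalar, the function is defined over an extension $S$, and Lemma~\ref{series}(1) applies. Hence the coordinate ring of $\bH_{m,\Kb}$ embeds in the domain $\Kb[[X]]$. The image of $\bH_{m+1}$ in $\bH_m$ is a closed subgroup containing $\rho_m(G)$.

(2) The congruence $a(F(Y,Y'))\equiv F(a(Y),a(Y'))$ modulo terms of degree $m+1$ is a closed condition on $\bA_m$, and it holds on $\rho_m(G)$. So $a$ is an automorphism of $F$. It follows that $c(a(X),Y)=a(c(X,a^{-1}(Y)))$.

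(3) Consider the ideal of $R[[X]]$ generated by the coefficients of $c(X,Y)-Y$, viewed as a series in $Y$. It is finitely generated, hence generated by the coefficients in degree at most $m$, for some $m$. So $\rho_m(x)=1$ implies $c(x,Y)=Y$, which gives the first property. Now take $x=\eps z$ with $\eps^2=0$ and $z\in\ker(\mathrm{d}\rho_m)$. We find that $\eps z$ commutes with $Y$, that is, $\Ad(Y)z=z$.
\end{proof}

\parag{Integrality of eigenvalues}\label{eigen}
Suppose that a square matrix of power series over $R$ has an eigenvector with entries in $\Kb$. Then the eigenvalue is a power series with coefficients in an extension of $R$. Indeed, its coefficients are eigenvalues of matrices over $R$, and they lie in the field generated over $K$ by the entries of the eigenvector.

\subsection{Solvable groups}

\begin{prop}\label{solvable}
Assume that $R/pR$ is infinite. If $G$ is solvable, then it is not finitely generated.
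\end{prop}

\begin{proof}
We may replace $R$ by its quotient by a nonmaximal prime containing $p$, so we assume that $R$ has characteristic $p$. Suppose that $G$ is solvable and finitely generated.

We first find, over some extension $S$, a nonzero homomorphism $f$ from $F$ to a commutative formal group law $F'$. Take $m$ as in Proposition~\ref{hull}(3); the group $\bH_m$ is connected and solvable. If it is not unipotent, then $\bH_1$ is not, and $\bH_1$ acts through a nontrivial character on a line in some exterior power of $\fg_\Kb$, by the Lie--Kolchin theorem. By~\ref{eigen}, this character gives a homomorphism to the multiplicative formal group. If $\bH_m$ is unipotent, then $\rho_m(G)$ is a finitely generated nilpotent pro-$p$ group of finite exponent, hence is finite. Then $\bH_m=1$, so $F$ is commutative and we take $f=\mathrm{id}$.

Let $v$ be a discrete valuation dominating $S$. Put $B=f(G)$ and $B_n=\{y\in B:v(y)\ge n\}$; these are open subgroups and $B_1=B$. The $p$-th power map of $F'$ has no linear term, so $B_n^p\subset B_{2n}$. If $G$ has $r$ generators, we get $|B/B_n|\le p^{r\lceil\log_2n\rceil}$. However, Lemma~\ref{series}(1) shows that $B_i\ne B_{i+1}$ for all $i$ in an infinite arithmetic progression. So $|B/B_n|$ grows at least exponentially, a contradiction.
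\end{proof}

\section{Cartan subgroups in characteristic $p$}\label{sec:cartan}

In this section $R$ has characteristic $p$ and $G$ is not solvable. Our goal is Proposition~\ref{commuting}, which provides commuting elements of $G$ with prescribed eigenvalues. We fix $m$ as in Proposition~\ref{hull}(3) and write $\rho=\rho_m$, $\bH=\bH_m$. The group $\bH$ is not solvable, since the kernel of $\rho$ on $G$ is central. We choose a maximal torus $\bT\subset\bH$ defined over $K$. Its centralizer $\bZ$ satisfies $\bZ_\Kb=\bT_\Kb\times\bU$ with $\bU$ unipotent. The torus $\bT$ acts faithfully on $\fg_\Kb$, with weights $\chi_1,\dots,\chi_d$. By \emph{roots} and \emph{coroots} we mean those of the maximal reductive quotient of $\bH_\Kb$.

\subsection{Construction}

Let $\hat C=\rho^{-1}(\bZ)$. This is a formal subgroup of $F_K$, and it is defined by equations that lie in $R[[X]]$.

\parag{Weight coordinates}\label{coordinates}
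Starting from $\bT_\Kb$, choose for each $l\ge m$ a maximal torus of $\bH_{l+1,\Kb}$ mapping onto the one chosen in $\bH_{l,\Kb}$. These maps of tori have unipotent kernels, so they are isomorphisms. By Proposition~\ref{hull}(2) we obtain an action of $\bT_\Kb$ on $F_\Kb$ by automorphisms, for which $\rho$ is equivariant. By complete reducibility, there are formal coordinates over $\Kb$ in which this action is linear and diagonal. Fix a cocharacter $\lambda$ of $\bT_\Kb$ which pairs nontrivially with each root and each nontrivial $\chi_i$. We let $V^-$, $V^0$, $V^+$ be the formal coordinate subspaces on which $\lambda$ has negative, zero and positive weights.

\begin{prop}\label{cartan}
{\rm (1)} We have $\hat C_\Kb=V^0$. In particular $\hat C$ is formally smooth.

\noindent{\rm (2)} There are a formal group law $C$ over $R$ and a homomorphism $\gamma:C\to F$ over $R$ which induces an isomorphism $C_K\simeq\hat C$. If $\tilde R$ is the normalization of $R$, we can arrange that $\gamma$ maps $C(\fm_{\tilde R})$ into $G$.
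\end{prop}

\begin{proof}
(1) By equivariance, $V^0\subset\hat C_\Kb$. Let $z$ be a tangent vector of $\hat C_\Kb$. Since $\mathrm{d}\rho(z)$ is fixed by $\bT$, the components of $z$ of nontrivial weight are killed by $\mathrm{d}\rho$. They vanish by Proposition~\ref{hull}(3). So $\hat C_\Kb$ has the same tangent space as its smooth subscheme $V^0$, and the two are equal.

(2) Let $e=\dim\hat C$. Choose $d-e$ equations of $\hat C$ in $R[[X]]$ with independent linear parts; they generate its ideal over $K$. After renumbering, the coordinates $X_1,\dots,X_e$ followed by these equations form a tuple $\varphi$ with nonzero Jacobian determinant. Apply Lemma~\ref{series}(2) with $\Delta$ chosen so that $\Delta\tilde R\subset R$. For $x=(x_1,\dots,x_e)$, put $\gamma(x)=\psi(\Delta^2x,0)$. This is a parametrization of $\hat C$, it lies in $\Delta R[[x]]^d$, and its first $e$ components are $\Delta^2x$. The group law in the coordinates $x$ is given by the first $e$ components of $\Delta^{-2}F(\gamma(x),\gamma(x'))$, which have coefficients in $R$.
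\end{proof}

\subsection{Characters}

We extend each character $\chi$ of $\bT_\Kb$ to $\bZ_\Kb$, trivially on $\bU$. Then $u_\chi:=\chi\circ\rho\circ\gamma$ is a character of $C_\Kb$. We view it as an element of the group $\cU$ of series in $\Kb[[x]]$ with constant term $1$. This group is a torsion-free $\ZZ_p$-module, so we get a $\ZZ_p$-linear map
\[
u:X^*(\bT_\Kb)\otimes\ZZ_p\longrightarrow\cU .
\]
Let $\Lambda$ be its kernel and $M$ its image.

\begin{lemma}\label{coroot}
There is a coroot $\alpha^\vee$ which vanishes on $\Lambda$.
\end{lemma}

\begin{proof}
An element of $\bH(\Kb)$ that normalizes $\bT$ lifts to an automorphism of $F_\Kb$, by Proposition~\ref{hull}. This automorphism preserves $\hat C_\Kb$ and permutes the $u_\chi$ accordingly. Hence $\Lambda$ is stable under the reflections $s_\alpha$. For $\chi\in\Lambda$ it follows that $\langle\chi,\alpha^\vee\rangle\alpha=\chi-s_\alpha\chi\in\Lambda$. As $M$ is torsion-free, it is enough to find a root $\alpha\notin\Lambda$.

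Suppose that all roots lie in $\Lambda$. Let $\pi:\bH_\Kb\to\bG$ be the adjoint semisimple quotient, which is nontrivial. The roots generate the character group of the torus $\pi(\bZ)$, so $\pi\rho$ is trivial on $V^0$. Let $\bU^\pm\subset\bG$ be the unipotent radicals of the opposite Borel subgroups defined by $\lambda$. The ideal of $\bU^+$ is generated by the functions vanishing at $1$ which have weight $\le0$ for conjugation by $\lambda$, see \cite[\S~2.1]{CGP15}. These pull back to $0$ on $V^+$, whose coordinates have positive weights. So $\pi\rho$ maps $V^+$ into $\bU^+$, and likewise $V^-$ into $\bU^-$. The multiplication $V^-\times V^0\times V^+\to F_\Kb$ is an isomorphism, since it is one on tangent spaces. Therefore $\pi\rho(X)$ lies in the closure of $\bU^-\bU^+$, a proper closed subset of $\bG$. This contradicts Proposition~\ref{hull}(1).
\end{proof}

The characters $u_\chi$ may have zero differential. We remedy this by extracting roots.

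\begin{lemma}\label{saturation}
Let $M^*$ be the set of $w\in\cU$ such that $w^{p^i}\in M$ for some $i$. There is an integer $j$ such that $(M^*)^{p^j}\subset M$. The $\ZZ_p$-module $M^*$ has a finite basis $w_1,\dots,w_l$, whose members are characters of $C$ with coefficients in an extension of $R$. Their linear parts are linearly independent over $\Kb$.
\end{lemma}

\begin{proof}
The submodules $M\cap\cU^{p^i}$ decrease and have trivial intersection. By compactness of $M$, one of them, say $M\cap\cU^{p^j}$, is contained in $M^p$. So if $w^{p^i}\in M$ with $i\ge j$, then $w^{p^{i-1}}\in M$. This proves the first claim, and shows that $M^*$ is free of finite rank. Its elements are characters, by uniqueness of $p$-th roots.

The group $\bU$ has a fixed vector in each weight space of $\fg_\Kb$. By~\ref{eigen}, the $u_{\chi_i}$ therefore have coefficients in some extension $S$. They generate $M$, so all elements of $M^*$ have coefficients in $S^{1/p^j}$.

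The kernel of $\dlog$ on $\cU$ is $\cU^p$, and $M^*\cap\cU^p=(M^*)^p$. Hence the forms $\dlog w_i$ are linearly independent over $\FF_p$. They are fixed by the Cartier operator, which is $p^{-1}$-linear, so they are linearly independent over $\Kb$. Finally they are invariant forms, so their values at the origin are independent too.
\end{proof}

\subsection{Commuting points}

The characters $w_i$ produce points of $C$ over an extension of $R$. The next lemma allows us to take the norm of such a point, although $C$ need not be commutative and the extension need not be separable.

\begin{lemma}\label{powers}
There is a power $q$ of $p$ with the following properties.

\noindent{\rm (1)} For each extension $S$, the $q$-th power of any element of $C(\fm_S)$ is central in $C(\fm_S)$.

\noindent{\rm (2)} For each $k\ge0$, the $q^k$-th power map of $C$ is given by series in $x_1^{p^k},\dots,x_e^{p^k}$ over $R$.
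\end{lemma}

\begin{proof}
The torus $\bT$ acts trivially on the Lie algebra of $\hat C$, so $\bZ$ acts unipotently on it. Thus the adjoint representation of $C$ satisfies $(\Ad(x)-1)^e=0$. It follows that the jets of any fixed order of the inner automorphisms of $C$ are unipotent, hence killed by a fixed power of $p$. Now Proposition~\ref{hull}(3), applied to $C$, gives~(1) for all large $q$.

In invariant frames, the differential of the $q$-th power map is
\[
1+\Ad(x)+\dots+\Ad(x)^{q-1}=(\Ad(x)-1)^{q-1}.
\]
This vanishes for $q>e$. So the map is given by series in the $x_i^p$, and (2) follows by iteration.
\end{proof}

\begin{prop}\label{commuting}
There exist an extension $S$ whose fraction field is normal over $K$, with automorphism group $\Gamma$; a nonzero element $\delta\in S$; a matrix $Q\in\mathrm{M}_d(S)$ with $\det Q\ne0$; integers $n_1,\dots,n_d$, not all zero; and pairwise commuting elements $g_y\in G$ indexed by $y\in1+\delta\fm_S$, such that the following hold.

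\noindent{\rm (1)} The matrices $Q^{-1}\Ad(g_y)Q$ are upper triangular, with diagonal entries in $S$.

\noindent{\rm (2)} Let $\fa\subset\fm_S$ be an ideal, and put $\fb=\fm_S\prod_{\sigma\in\Gamma,\,\sigma\ne1}\sigma(\fa)$. If $y\in1+\delta\fb$, these diagonal entries are congruent to $y^{n_1},\dots,y^{n_d}$ modulo $\fa$.
\end{prop}

\begin{proof}
Choose a basis of $\fg_\Kb$ in which $\bZ$ is upper triangular, with diagonal $\chi_1,\dots,\chi_d$ after renumbering. Choose $S$, with normal fraction field, containing the coefficients of the $w_i$ and the entries of a nonzero scalar multiple $Q$ of the matrix of this basis. By Lemmas~\ref{coroot} and~\ref{saturation}, there is a linear form $\ell:M^*\to\ZZ_p$ such that $\ell(u_\chi)=p^j\langle\chi,\alpha^\vee\rangle$ for all $\chi$.

Complete $w_1-1,\dots,w_l-1$ by some of the coordinates $x_i$ to a tuple with Jacobian determinant $\Delta\ne0$. Let $\psi$ be its inverse, and put $\delta=\Delta^2$. Given $y\in1+\delta\fm_S$, write $y^{\ell(w_i)}=1+\delta b_i$ with $b_i\in\fm_S$. By Lemma~\ref{series}(2), we can define
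\[
x_y:=\psi(\delta b_1,\dots,\delta b_l,0,\dots,0)\in C(\fm_S).
\]
The coordinates of $x_y$ lie in the ideal $(b_1,\dots,b_l)$. We have $w_i(x_y)=y^{\ell(w_i)}$, hence $u_\chi(x_y)=y^{p^j\langle\chi,\alpha^\vee\rangle}$.

Let $p^k$ be the inseparable degree of $\Frac(S)/K$, take $q$ as in Lemma~\ref{powers}, and set
\[
z_y:=\Big(\prod_{\sigma\in\Gamma}\sigma(x_y)^q\Big)^{q^k}.
\]
The factors of the product are central in $C(\fm_S)$. So the product is fixed by $\Gamma$, and the $p^k$-th powers of its coordinates lie in $\tilde R$. By Lemma~\ref{powers}(2), we get $z_y\in C(\fm_{\tilde R})$. Thus the elements $g_y:=\gamma(z_y)$ lie in $G$, and they commute with each other. The matrix $Q^{-1}\Ad(g_y)Q$ is upper triangular, with diagonal entries
\[
u_{\chi_i}(z_y)=\prod_{\sigma\in\Gamma}u_{\chi_i}(\sigma(x_y))^{q^{k+1}} .
\]
If $y\in1+\delta\fb$, then the $b_i$ lie in $\fb$, so $\sigma(x_y)\equiv0$ modulo $\fa$ for all $\sigma\ne1$. This gives (2) with $n_i=p^jq^{k+1}\langle\chi_i,\alpha^\vee\rangle$. These integers are not all zero, because $\bT$ acts faithfully on $\fg_\Kb$.
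\end{proof}

\section{The failure of finite presentation}\label{sec:main}

We now prove Theorem~\ref{thmA}, restated below. Characteristic $0$ is treated in Subsection~\ref{sub:zero}. Characteristic $p$ is treated in Subsection~\ref{sub:p}, after a lemma of commutative algebra in Subsection~\ref{sub:curves}.

\begin{theorem}\label{main}
If $\dim R\ge2$, then no compact $R$-analytic group of positive dimension is finitely presented.
\end{theorem}

Such a group is commensurable with $F(\fm)$ for some $F$, so it is enough to consider $G$. In the whole section we suppose that $\dim R\ge2$ and that $G$ has a finite presentation with fewer than $r$ relations. We shall contradict Proposition~\ref{bound}. Note that $G$ is not solvable, by Proposition~\ref{solvable}.

\subsection{Proof of the main theorem: characteristic $0$}\label{sub:zero}

\parag{Commuting elements}
The formal group $F_K$ is the Campbell--Hausdorff group of $\fg_K$. So $\fg_K$ is not solvable, and by Cartan's criterion there is $Z\in\fg$ such that $\kappa:=\Tr((\ad Z)^2)\ne0$.

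Dividing successively by primes of height one, we find a quotient domain $\bar R$ of $R$, of dimension $2$, in which $p\kappa\ne0$. It is finite over a subring $P=\ZZ_p[[t]]$. Its normalization $S$ is Cohen--Macaulay, hence free over $P$. The adjoint action on $S^d$ thus gives a continuous representation $G\to\GL_n(P)$. The quadratic form $z\mapsto\Tr_{S/P}(z^2\kappa)$ is nondegenerate over $\Frac(P)$, so it does not vanish on $\bar R$. After multiplying $Z$ by an element of $R$, we may therefore assume that the matrix $\Theta\in\mathrm{M}_n(P)$ of $\ad Z$ satisfies
\[
\tau:=\Tr(\Theta^2)\ne0 .
\]

Let $D$ be the invariant derivation of $R[[X]]$ defined by $Z$. The one-parameter subgroup of $F_K$ tangent to $Z$ is $e(y)=\sum_{i\ge1}(D^iX)(0)\,y^i/i!$, and $e(p^2y)$ has coefficients in $R$. For $a\in P$, choose a lift $\hat a\in R$ and put $g(a)=e(p^4\hat a)\in G$. These elements commute with each other, and $g(a)$ acts on $P^n$ by $\exp(p^4a\Theta)$.

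\parag{Commutators at a cyclotomic point}
Put $T=1+t$. Let $\zeta$ be a primitive $p^\nu$-th root of unity; we write $a\mapsto a(\zeta)$ for the surjection $P\to\ZZ_p[\zeta]$ that sends $T$ to $\zeta$. Choose a field $L$ of degree at most $3\cdot n!$ over $\QQ_p(\zeta)$, with more than five elements in its residue field, and containing the eigenvalues $\lambda_1,\dots,\lambda_n$ of $\Theta(\zeta)$. Let $O$ be its ring of integers. In a suitable basis of $O^n$, the matrix $\Theta(\zeta)$ is upper triangular. The representation $G\to\GL_n(O)$ and the Hilbert symbol define a pairing $\langle\,,\rangle_\zeta$. By \eqref{eq:comm} and Lemma~\ref{hilbert}(1), with $a,b,\tau$ evaluated at $\zeta$, we have:
\[
\langle g(a),g(b)\rangle_\zeta=2\sum_iE\big(p^4a\lambda_i\,\mathrm{d}(b\lambda_i)\big)=E\big(p^4(2\tau a\,\mathrm{d}b+ab\,\mathrm{d}\tau)\big).
\]
Consequently:
\begin{equation}\label{eq:zero}
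\langle g(a),g(T)\rangle_\zeta-\langle g(aT),g(1)\rangle_\zeta=E(2p^4\tau a\,\mathrm{d}\zeta)=\big(\exp(2p^8(\tau aT)(\zeta)),\,\zeta\big).
\end{equation}

\parag{Independence}
By Weierstrass preparation, there is an integer $c$ such that $\tau(\zeta)$ divides $p^c$ whenever $\nu$ is large. Take large integers $\nu_1<\dots<\nu_r$, with corresponding roots of unity $\zeta_j$ and fields $L_j$. For $i\ne j$, the value at $\zeta_j$ of the $p^{\nu_i}$-th cyclotomic polynomial divides $p$. Hence there are elements $a_j\in P$ such that
\[
a_j(\zeta_i)=0\ \text{ for } i\ne j,\qquad(\tau a_jT)(\zeta_j)=p^{c+r}.
\]
For $a=a_j$, the expression \eqref{eq:zero} vanishes at $\zeta_i$ for $i\ne j$. At $\zeta_j$ it equals $(\alpha,\zeta_j)$, where $\alpha=\exp(2p^{8+c+r})\in\ZZ_p^\times$. The $p$-adic valuation of $\alpha^{[L_j:\QQ_p]}-1$ is
\[
v_p(2)+8+c+r+(\nu_j-1)+v_p\big([L_j:\QQ_p(\zeta_j)]\big).
\]
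This is less than $2\nu_j$ if $\nu_1$ is large enough, and then $(\alpha,\zeta_j)\ne0$ by Lemma~\ref{hilbert}(2). So the subgroup of $\bigoplus_j\ZZ/p^{\nu_j}$ generated by the commutators meets each of the $r$ summands nontrivially. This contradicts Proposition~\ref{bound}. \qed

\subsection{Thickened curves}\label{sub:curves}

In characteristic $p$, the following lemma is the only place where the hypothesis $\dim R\ge2$ is used.

\begin{lemma}\label{curve}
Assume that $R$ has characteristic $p$. Let $S$ be an extension of $R$ and $\Gamma=\Aut(\Frac(S)/K)$. Let $0\ne f\in S$ and $m\ge1$. There exist a finite field $k$ and a continuous ring homomorphism with open image
\[
\pi:S\longrightarrow B=k((a))[b]/(b^m)
\]
such that $\pi(f)$ is a unit, and $\pi(\sigma(\ker\pi))$ contains a unit for each $\sigma\in\Gamma$, $\sigma\neq1$.
\end{lemma}

\begin{proof}
We may replace $f$ by a multiple such that $S[1/f]$ is regular. Let $t_1,\dots,t_n$ be a system of parameters of $R$, so $n\ge2$. Choose $\theta\in S$ with trivial stabilizer in $\Gamma$, and put $\theta'=t_n+t_1\theta$. Then $S$ is finite over the power series ring $P=\FF_p[[t_1,\dots,t_{n-1},\theta']]$. The element $ft_1\prod_{\sigma\ne1}(\sigma\theta-\theta)$ divides some nonzero $f_0\in P$. A nonzero power series has finitely many irreducible factors, so we can choose successively integers $e_n,\dots,e_2\ge1$ such that $f_0$ does not lie in the prime ideal
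\[
(t_2-t_1^{e_2},\ \dots,\ t_{n-1}-t_1^{e_{n-1}},\ \theta'-t_1^{e_n})\subset P .
\]
Let $\fp$ be a prime of $S$ above it. Then $\dim S/\fp=1$, we have $ft_1\notin\fp$, and $S_\fp$ is regular of dimension $n-1\ge1$. For $\sigma\ne1$, the element $\sigma(\theta'-t_1^{e_n})$ is congruent to $t_1(\sigma\theta-\theta)$ modulo $\fp$. Hence $\sigma(\fp)\not\subset\fp$.

Let $z_1,\dots,z_{n-1}$ be a regular system of parameters of $S_\fp$. Put $B=S_\fp/(z_1^m,z_2,\dots,z_{n-1})$, and let $\pi:S\to B$ be the natural map. The radical of $\ker\pi$ is $\fp$, which gives the assertions about units. The ring $\pi(S)$ is finite over $\FF_p[[t_1]]$ and $B=\pi(S)[1/t_1]$. So $B$ is a finite $\FF_p((t_1))$-algebra in which $\pi(S)$ is a lattice. Its residue field is a local field $k((a))$. The field $k$ lifts to $B$ by Hensel's lemma, and any lift of $a$ is topologically nilpotent. This gives a continuous section $k((a))\to B$, and hence an isomorphism of topological rings $k((a))[b]/(b^m)\simeq B$ sending $b$ to $z_1$.
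\end{proof}

\subsection{Proof of the main theorem: characteristic $p$}\label{sub:p}

We take $S,\Gamma,\delta,Q,n_i,g_y$ from Proposition~\ref{commuting}. Choose $\nu$ such that $p^\nu$ does not divide the positive integer $2\sum n_i^2$. Apply Lemma~\ref{curve} with $m=p^\nu+1$ and with $f$ a nonzero element of $\delta\det(Q)\,\fm_S$. Put $\fa=\ker\pi$, and let $\fb$ be as in Proposition~\ref{commuting}(2). The ideal $\pi(\delta\fb)$ of $\pi(S)$ contains a unit of $B$, so it is open in $B$.

\parag{An integral representation}
By the Iwasawa decomposition, there is an upper triangular matrix $U\in\GL_d(k((a)))$ such that $Q_1:=\pi(Q)U$ reduces modulo $b$ to an element of $\GL_d(k[[a]])$. The ring $\pi(S)$ is compact, so it is contained in $k[[a]]+bB$. After replacing $b$ by $a^{-i}b$ with $i$ large, we may assume that $\pi(S)$ and the entries of $Q_1$ lie in
\[
A:=k[[a]][b]/(b^m).
\]
We obtain a continuous representation $G\to\GL_d(A)$, $g\mapsto Q_1^{-1}\pi(\Ad g)Q_1$. For $y\in1+\delta\fb$, the image of $g_y$ is upper triangular with diagonal entries $\pi(y)^{n_i}$.

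\parag{Independence}
Choose $h$ prime to $p$ and so large that $a^hA\subset\pi(\delta\fb)$. Then there are elements $y$ and $y_n$ of $1+\delta\fb$, for $h\le n<h+r$, such that $\pi(y)=1-a^h$ and $\pi(y_n)=1-a^nb$. Let $k'$ be a finite extension of $k$ with more than five elements. We map $A$ to $k'[a,b]/(a^N,b^m)$ and use the symbol $s$ of Lemma~\ref{diffsymbol}. Formula \eqref{eq:comm} gives:
\[
\langle g_{y_n},g_y\rangle=\Big(2\sum_in_i^2\Big)\,s(1-a^nb,\,1-a^h).
\]
By the choice of $\nu$, these $r$ elements generate a group containing $(\ZZ/p)^r$. This contradicts Proposition~\ref{bound}, and the proof of Theorem~\ref{main} is complete. \qed

\section{Perfect groups and analytic representations}\label{sec:perfect}

In this last section we complete the answer to the question of Lubotzky and Shalev, and we record a consequence of Theorem~\ref{thmA} for representations with open image.

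\subsection{Perfect groups and the dual numbers}

For a complete local ring $A$ and an ideal $\fa$, we write $\SL_4(A,\fa)$ for the kernel of $\SL_4(A)\to\SL_4(A/\fa)$. Let $R[\eps]$ be the ring of dual numbers, with $\eps^2=0$. The groups
\[
G_0=\SL_4(R,\fm)\quad\text{and}\quad G_1=\SL_4(R[\eps],\fm R[\eps])
\]
are $R$-standard, of dimensions $15$ and $30$. They are $R$-perfect, since $\mathfrak{sl}_4$ is perfect over any commutative ring.

\begin{theorem}\label{perfect}
{\rm (1)} If $R$ has dimension $1$ and characteristic $0$, all $R$-perfect groups are finitely presented.

\noindent{\rm (2)} If $R$ has dimension $1$ and characteristic $p$, then $G_0$ is finitely presented and $G_1$ is not.

\noindent{\rm (3)} If $R$ has dimension at least $2$, no $R$-perfect group is finitely presented.
\end{theorem}

\begin{proof}
In case~(1) the groups are $p$-adic analytic, and (3) is contained in Theorem~\ref{main}. In case~(2), the ring $R$ is open in its normalization $k[[a]]$.

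The statement about $G_0$ is known; we recall the argument. The group $\SL_4(k[a])$ is finitely presented \cite{RS76} and has trivial congruence kernel \cite{BMS67}. So $\SL_4(k[[a]])$ is a direct factor of a finitely presented profinite group. Hence it is finitely presented, and so is its open subgroup $G_0$.

For $G_1$ we use the symbol that underlies van der Kallen's computation of $K_2$ of the dual numbers \cite{vdK71}. Let $k'$ be a finite extension of $k$ with more than five elements, and $A=k'[a,\eps]/(a^N,\eps^2)$. Write the units of $A$ as $u=u_0(1+\eps u_1)$ with $u_0,u_1\in k'[a]/(a^N)$, and put
\[
s(u,v)=\frac{u_1}{v_0}\frac{\mathrm{d}v_0}{\mathrm{d}a}-\frac{v_1}{u_0}\frac{\mathrm{d}u_0}{\mathrm{d}a}\ \in\ k'[a]/(a^{N-1}).
\]
This is bimultiplicative and vanishes for $v=-u$. It vanishes also for $v=1-u$, because then $v_0=1-u_0$ and $v_0v_1=-u_0u_1$. So $s$ is a symbol. Choose $h$ prime to $p$ such that $a^hk[[a]]\subset\fm$, and take $u=1+\eps a^n$ and $v=1+a^h$ with $n\ge h$. The matrices $\diag(u,u^{-1},1,1)$ and $\diag(v,1,v^{-1},1)$ are commuting elements of $G_1$. By Proposition~\ref{steinberg}, the commutator of their lifts is
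\[
s(u,v)=h\,a^{n+h-1}/(1+a^h).
\]
These elements are linearly independent over $\FF_p$ for $h\le n<N-h$. Since $N$ is arbitrary, Proposition~\ref{bound} shows that $G_1$ is not finitely presented.
\end{proof}

\subsection{Kernels of analytic representations}

\begin{corollary}
Let $\Pi$ be a finitely presented pro-$p$ group. Let $N$ be the kernel of a continuous homomorphism with open image from $\Pi$ to an $R$-analytic group of positive dimension. If $\dim R\ge2$, then $N/\overline{N^p[N,\Pi]}$ is infinite.
\end{corollary}

\begin{proof}
Otherwise $N$ is finitely generated as a closed normal subgroup. Then $\Pi/N$ is a finitely presented compact $R$-analytic group, contrary to Theorem~\ref{main}.
\end{proof}

This applies for instance to the pro-$p$ completion of a finitely presented abstract group, and to the Galois group of the maximal $p$-extension of a number field unramified outside a finite set of places.

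\end{document}
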